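\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{Sorting $X+Y$ in $O(n^2(\log\log n)^2)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $n^2$ pairwise sums of two lists of $n$ real numbers can be sorted in $O(n^2(\log\log n)^2)$ expected time on a real RAM without the floor function. Fredman [1976] proved that $O(n^2)$ comparisons suffice for this problem, but whether any algorithm runs in $o(n^2\log n)$ time has remained open. As consequences, the same bound holds for Real 4SUM and for sorting the $L_1$ or $L_\infty$ distances among $n$ points in constant dimension.

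The algorithm relies on Fredman's trick, which Chan and Xu [SOSA 2024] used to remove zero-weight $4$-cycles from Exact Triangle instances. We apply it to nearly equal sums, and replace the input by long integers that answer most of the relevant comparisons correctly. We then search among the sums of these integers by showing that each row and column of the table of sums needs only polylogarithmically many scales.
\end{abstract}

\section{Introduction}

In this paper, we give a faster algorithm for a classical sorting problem.

In the \emph{Sorting $X+Y$} problem, we are given lists $X=(x_1,\ldots,x_n)$ and $Y=(y_1,\ldots,y_n)$ of real numbers, and we must output the $n^2$ pairs $(i,j)$ in nondecreasing order of $x_i+y_j$. Mergesort takes $O(n^2\log n)$ time. Whether the structure of the input allows $o(n^2\log n)$ time is a question from the 1970s, attributed to Berlekamp \cite{Fre76a}; it is Problem~41 of The Open Problems Project \cite{TOPP}. We answer it positively.

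\begin{theorem}\label{thm:main}
Sorting $X+Y$ can be solved by a Las Vegas algorithm in $O(n^2(\log\log n)^2)$ expected time on a real RAM.
\end{theorem}

Our real RAM has $+,-,\times,\div$ and comparisons on real registers, and the usual operations on $O(\log n)$-bit words, including drawing a random word. It cannot round a real number to an integer. In this model, sorting $N$ unrelated reals needs $\Omega(N\log N)$ time \cite{Ben83}.

\paragraph{Previous work.}
Harper, Payne, Savage and Straus \cite{HPSS75} saved a constant factor in the number of comparisons. Fredman \cite{Fre76a} reduced this number to $O(n^2)$, without an efficient way to choose the comparisons. Lambert \cite{Lam92} and Steiger and Streinu \cite{SS95} gave explicit algorithms with $O(n^2)$ comparisons, but their total time is not $o(n^2\log n)$. Kane, Lovett and Moran \cite{KLM19} later found linear decision trees of depth $O(n\log^2n)$. To the best of our knowledge, none of these results has led to a better running time. Faster general-purpose sorting is known only for integers that fit in a word \cite{HT02}, or with rounding and unit-cost operations on unbounded integers \cite{Han20}.

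Recently, Alman and Vassilevska Williams \cite{AV26} presented polynomially faster algorithms for 3SUM and APSP, and Fischer, Polak and Schmidt \cite{FPS26a,FPS26b} reduced the real versions of these problems to the integer versions. Those works save polynomial factors on problems whose output is far smaller than the running time. Here every one of the $n^2$ sums must be handled in $o(\log n)$ time, and we do not use their results.

\paragraph{From real numbers to long integers.}
We use Fredman's trick, as does Chan and Xu's reduction to Exact Triangle with few zero-weight $4$-cycles \cite[Section~2]{CX24}, which builds on \cite{CVX23}. If a pair of nodes lies on many such cycles, Fredman's trick\footnote{That is, rewriting $(a+b)-(c+d)$ as $(a-c)-(d-b)$ \cite{Fre76b}.} expresses many edge weights through few parameters. If the cycles are few, random sampling of the nodes takes over.

We use a similar dichotomy for near-equalities $a+b\approx c+d$, and sample about $n^{2/3}$ input numbers as \emph{seeds}. If a pair $(a,c)$ occurs in many near-equalities, then $a-c$ is close to a difference of two seeds, and by Fredman's trick so is $d-b$. The other near-equalities are spread out, so most numbers occurring in them are close to a combination of three seeds. A single minimum spanning tree records these approximations at all scales. What remains has dimension below $n^{2/3}$, where cubic-time linear algebra is affordable. In Section~\ref{sec:real}, this yields integers of $O(n)$ words that can stand in for the input.

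\paragraph{Searching among long integers.}
Long integers do not yet solve the problem. Binary search for the first word in which two sums differ costs $\Theta(\log n)$ time, which is what we are trying to avoid. In Section~\ref{sec:int}, we prove that the word that matters for $x_i+y_j$ can usually be found in one of three lists of polylogarithmic size: one for row $i$, one for column $j$, and one shared by all sums. Section~\ref{sec:main} combines the two parts.

\paragraph{Conventions.}
By padding, $n$ is a large power of two, and logarithms are in base $2$. Throughout,
\[ s:=\log^8 n,\qquad \eta:=1/\log^2 n. \]
A \emph{sum} is a pair $(i,j)$ together with its value. Equal values are ordered lexicographically by $(i,j)$. The \emph{rank distance} of two sums is the difference of their positions in sorted order. ``W.h.p.'' means with probability $1-O(1/n)$. We analyze the algorithm assuming that the few events stated to hold w.h.p.\ do hold; Section~\ref{sec:main} accounts for their failure.

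\section{From Real Numbers to Long Integers}\label{sec:real}

In this section, we construct integers $\tilde x_i,\tilde y_j$ whose sums behave like the real sums on most search paths of a random search tree. We treat the $2n$ inputs as distinct items even if their values coincide. A \emph{comparison} is a pair of distinct sums $a+b$ and $c+d$, and its \emph{margin} is $\rho=|a+b-c-d|$.

Make each input a \emph{seed} independently with probability
\[ \beta:=\frac{1}{\eta\,(ns)^{1/3}}. \]
W.h.p., the number $m$ of seeds is $\Theta(\beta n)$, so $m^3=O(n^2/\log^2n)$. Let $W$ be the set of numbers $\pm u\pm u'\pm u''$, where each of $u,u',u''$ is a seed or $0$. Let $V$ consist of the inputs and an extra item $0$. For $a,c\in V$, define
\[ \wt(a,c):=\min_{w\in W}|a-c-w|. \]
Since $W=-W$, Fredman's trick shows that every comparison satisfies
\begin{equation}\label{eq:fredman}
|\wt(a,c)-\wt(b,d)|\le\rho.
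\end{equation}
Call a comparison \emph{tame} if one of the following holds:
\begin{itemize}
\item[(i)] $\wt(a,c)\le2\rho$ and $\wt(b,d)\le2\rho$, possibly after exchanging the names $c$ and $d$;
\item[(ii)] $\wt(u,0)\le\rho$ for every $u\in\{a,b,c,d\}$.
\end{itemize}
The first lemma resembles the dichotomy in \cite{CX24}.

\begin{lemma}\label{lem:tame}
Let $G$ be a fixed set of comparisons in which every sum occurs at most $2s$ times. The expected number of comparisons in $G$ that are not tame is $O(\eta n^2s)$.
\end{lemma}
\begin{proof}
A comparison whose two sums share an input satisfies (i) by \eqref{eq:fredman}, so assume that each comparison involves four distinct inputs. Order $G$ by increasing margin, breaking ties in a fixed way. A \emph{cross pair} of a comparison consists of one input from each of its sums. Let $P:=\lceil1/(\eta\beta^2)\rceil$. Call a comparison \emph{rare} if, for each of its four cross pairs, it is among the first $P$ comparisons having that cross pair. Rarity does not depend on the seeds. We will use $s\beta\le1$, and the inequality $\Pr[\xi=0]\le\mathrm{Var}[\xi]/\mathbb{E}[\xi]^2$.

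\paragraph{Comparisons that are not rare.}
Suppose $a+b$ versus $c+d$ has margin $\rho$ and comes after the first $P$ comparisons with cross pair $\{a,c\}$. Each of these $P$ comparisons has two further inputs. Let $\xi$ count those in which both are seeds, so $\mathbb{E}[\xi]=P\beta^2$. One further input is shared by $O(s)$ of them, since it forms a sum with $a$ or with $c$. Two further inputs are shared by at most two. Hence
\[ \Pr[\xi=0]=O\!\left(\frac{P\beta^2+Ps\beta^3}{P^2\beta^4}\right)=O(\eta). \]
If $\xi>0$, then $a-c$ is within $\rho$ of a difference of two seeds. Thus $\wt(a,c)\le\rho$, and (i) follows from \eqref{eq:fredman}.

\paragraph{Rare comparisons.}
Let $R:=\eta ns$. For each input, set aside the first $R$ rare comparisons involving it, or all of them if there are fewer. This sets aside $O(\eta n^2s)$ comparisons in total.

Consider a remaining rare comparison with margin $\rho$, and one of its inputs $a$. Each of the $R$ comparisons set aside for $a$ has three further inputs. Let $\xi$ count those in which all three are seeds, so $\mathbb{E}[\xi]=R\beta^3$. One further input $u$ is shared by at most $2s+P$ of them: either it forms a sum with $a$, or $\{a,u\}$ is a cross pair and rarity applies. Two further inputs are shared by $O(s)$ of them, since one forms a sum with $a$ or they form a sum together. Three are shared by at most two. Hence
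\[ \Pr[\xi=0]=O\!\left(\frac{R\beta^3+Rs\beta^4+R(s+P)\beta^5}{R^2\beta^6}\right)
=O\!\left(\frac1{\eta R\beta^3}\right)=O(\eta). \]
If $\xi>0$, then $\wt(a,0)\le\rho$. By a union bound over the four inputs, (ii) holds with probability $1-O(\eta)$.

Since $|G|\le n^2s$, the lemma follows.
\end{proof}

We also need a standard sampling lemma \cite{KKT95}, which we prove by backwards analysis as in \cite{Cha98}.

\begin{lemma}\label{lem:sample}
Consider a matroid of rank at most $r$ with weighted elements, in which each sum $q$ is assigned a finite set $F(q)$ of elements. Draw $M$ sums independently and uniformly, and let $F$ be the union of their sets. Then for a fresh uniform sum $q$, with probability at least $1-r/(M+1)$, every $f\in F(q)$ is spanned by the elements of $F$ of weight at most that of $f$.
\end{lemma}
\begin{proof}
Run the greedy algorithm for a minimum-weight basis on the disjoint union of the sets of all $M+1$ draws. If the property fails for one draw with respect to the other $M$, the basis must contain an element from that draw. So it fails for at most $r$ draws, and the draws are exchangeable.
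\end{proof}

The next lemma shortens the gaps between the scales of a real vector. Its goal resembles that of Frank and Tardos \cite{FT87}, but it preserves fewer signs and needs only orthogonal projections. Let $K:=32n$.

\begin{lemma}\label{lem:compress}
Let $z\in\R^N$ with $m\le N\le4n$. Let $F$ consist of the $N$ unit vectors and $M\le n^{O(1)}$ integer vectors of $\ell_1$-norm at most $K$ supported on the first $m$ coordinates. Call $g\in\Z^N$ \emph{covered} if $\|g\|_1\le K$ and
\[ g\in\mathrm{span}\{f\in F:\ |f\cdot z|\le K|g\cdot z|\}. \]
In $O((M+m)m^2+(M+mn)\log n+n^2)$ time, we can compute $\tilde z\in\Z^N$ with entries of $O(n\log n)$ bits such that for every covered $g$:
\begin{itemize}
\item if $g\cdot z=0$, then $|g\cdot\tilde z|\le K$;
\item otherwise, $g\cdot\tilde z$ has the sign of $g\cdot z$, and $|g\cdot\tilde z|\ge K^8$.
\end{itemize}
\end{lemma}
\begin{proof}
Scan $F$ by increasing $|f\cdot z|$ and greedily select a basis $f_1,\ldots,f_N$. Put $a_t:=|f_t\cdot z|$. Let $f_1^*,\ldots,f_N^*$ be the Gram--Schmidt vectors, and let $p_t$ be the orthogonal projection of $z$ onto the span of $f_1,\ldots,f_t$, with $p_0=0$. Then
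\begin{equation}\label{eq:dt}
d_t:=p_t-p_{t-1}=\frac{f_t\cdot z-f_t\cdot p_{t-1}}{\|f_t^*\|_2^2}\,f_t^*.
\end{equation}
We will rescale $d_t$ by a factor $\lambda_t\ge0$. Write
\[ h_t:=\sum_{\tau\le t}\|d_\tau\|_1,\qquad H_t:=1+\sum_{\tau\le t}\lambda_\tau\|d_\tau\|_1,\qquad \Gamma:=K^{10}. \]
Call $t$ a \emph{break} if $a_t>\Gamma h_{t-1}$. Starting from $\lambda_0=0$, set $\lambda_t:=\Gamma H_{t-1}/a_t$ at a break, and $\lambda_t:=\lambda_{t-1}$ otherwise. Note that $d_t=0$ as long as $a_t=0$, so the first $t$ with $a_t>0$ is a break. Let $z':=\sum_t\lambda_td_t$.

We obtain $\tilde z$ by rounding $z'$ to integers. On the first $m$ coordinates, the error is at most $1$. On every other coordinate $e$, we keep only $O(\log n)$ leading bits, with error at most $1+|z'_e|/K^3$. Zero is rounded to zero.

\paragraph{Bit length.}
We claim that
\begin{equation}\label{eq:inv}
\lambda_th_{t-1}\le H_{t-1}\quad\text{and}\quad\lambda_ta_t\le\Gamma H_{t-1}.
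\end{equation}
At a break, both follow from the definitions. Otherwise, the first follows by induction, because $\lambda_t=\lambda_{t-1}$, and the second follows from the first and $a_t\le\Gamma h_{t-1}$. By \eqref{eq:dt} and \eqref{eq:inv},
\[ \lambda_t\|d_t\|_1\le\frac{\sqrt N\,\lambda_t(a_t+Kh_{t-1})}{\|f_t^*\|_2}\le\frac{\sqrt N(\Gamma+K)H_{t-1}}{\|f_t^*\|_2}. \]
As $\|f_t^*\|_2\le K$, we get $H_t\le3K\Gamma H_{t-1}/\|f_t^*\|_2$. The product of the $\|f_t^*\|_2$ is the absolute determinant of a nonsingular integer matrix, so it is at least $1$. Therefore $\|z'\|_1\le H_N\le(3K\Gamma)^N=2^{O(n\log n)}$.

\paragraph{Correctness.}
Let $g\ne0$ be covered, and let $t$ be the last index with $a_t\le K|g\cdot z|$. Then $g$ is spanned by $f_1,\ldots,f_t$, so $g\cdot d_\tau=0$ for $\tau>t$. For a coordinate $e>m$, the only vector of $F$ that touches it is its unit vector. This is some $f_\tau$, and then $|z'_e|=\lambda_\tau\|d_\tau\|_1=\lambda_\tau a_\tau$. Moreover, $g_e\ne0$ implies $\tau\le t$.

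If $g\cdot z=0$, then $d_1=\cdots=d_t=0$. So $g\cdot z'=0$, and rounding changes this by at most $K$.

Otherwise, let $b\le t$ be the last break up to $t$, and put $\Lambda:=\lambda_b|g\cdot z|$. Then $\Lambda\ge\lambda_ba_b/K=K^9H_{b-1}$. Since $\lambda_\tau=\lambda_b$ for $b\le\tau\le t$, \eqref{eq:inv} gives
\[ |g\cdot z'-\lambda_b\,g\cdot z|=\Big|\sum_{\tau<b}(\lambda_\tau-\lambda_b)\,g\cdot d_\tau\Big|\le2KH_{b-1}. \]
Each coordinate $e>m$ with $g_e\ne0$ has $|z'_e|\le\max\{H_{b-1},\lambda_ba_t\}\le K\Lambda$. Thus rounding contributes at most $K+\Lambda/K$. The total error is at most $\Lambda/2$, and $\Lambda/2\ge K^8$.

\paragraph{Running time.}
After sorting, the basis and the Gram--Schmidt vectors take $O((M+m)m^2)$ time, as only the first $m$ coordinates are involved. The vectors $p_t$ and $z'$ take $O(N^2)$ time. To round, precompute the first $O(n\log n)$ powers of two as reals, and extract one bit at a time by comparing and subtracting. This costs $O(n\log n)$ for each of the first $m$ coordinates. For each other coordinate, we find the leading bit by binary search and spend $O(\log n)$ time in all. Writing out $\tilde z$ takes $O(n^2)$ time.
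\end{proof}

Now let $Z$ contain each sum independently with probability $1/s$. Insert the sums of $Z$ in random order into a binary search tree $\mathcal B$. W.h.p., $|Z|=O(n^2/s)$ and $\mathcal B$ has height $O(\log n)$. The \emph{comparisons of} a sum $q\notin Z$ are those made when searching for $q$ in $\mathcal B$. (Sums in $Z$ have none.) Given integers $\tilde x_i,\tilde y_j$, call $q$ \emph{faithful} if all its comparisons have the same outcome for the integers as for the reals.

\begin{theorem}\label{thm:real}
In $O(n^2)$ expected time, we can compute $Z$, $\mathcal B$, and integers $\tilde x_i,\tilde y_j$ of $O(n\log n)$ bits with $n^2$ distinct sums, such that the expected number of unfaithful sums is $O(n^2/\log n)$.
\end{theorem}
\begin{proof}
Build $\mathcal B$, choose the seeds independently of it, and sort $W$.

\paragraph{Most sums have only tame comparisons.}
If $q$ and $q'$ have rank distance $\Delta$, then $q'$ is on the search path of $q$ with probability at most $\min\{1/s,1/\Delta\}$. Indeed, $q'$ must be in $Z$, and must be inserted before every other member of $Z$ lying between the two. For each $t\ge1$, apply Lemma~\ref{lem:tame} to the pairs with rank distance in $((t-1)s,ts]$. The expected number of comparisons made that are not tame is at most
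\[ \sum_{t\le n^2}O(\eta n^2s)\cdot\frac{2}{ts}=O(n^2/\log n). \]

\paragraph{A spanning tree on the inputs.}
Each comparison $a+b$ versus $c+d$ \emph{proposes} all edges among $a,b,c,d,0$, with weights $\wt$. Draw $n\log n$ random sums. Let $T$ be a minimum spanning tree on $V$ of the graph formed by the edges their comparisons propose and all edges $\{u,0\}$. Apply Lemma~\ref{lem:sample} to the graphic matroid. All but an expected $O(1/\log n)$ fraction of the sums $q$ satisfy:
\begin{itemize}
\item[(A)] for every edge $\{u,u'\}$ proposed by a comparison of $q$, all edges on the path from $u$ to $u'$ in $T$ have weight at most $\wt(u,u')$.
\end{itemize}

Root $T$ at $0$. For each edge $e$ from a node $u$ to its parent $u'$, write $u=u'+w_e+z_e$, where $w_e\in W$ and $|z_e|=\wt(u,u')$. Let $z\in\R^{m+2n}$ list the values of the seeds, followed by the numbers $z_e$. Summing along the path to the root, and expanding each $w_e$ into seeds, gives $u=g_u\cdot z$ for an integer vector $g_u$ with $\|g_u\|_1\le8n$. A comparison thus has a vector $g=g_a+g_b-g_c-g_d$ with $\|g\|_1\le K$ and $|g\cdot z|=\rho$. Its \emph{seed part} $\bar g$ is obtained by zeroing all but the first $m$ coordinates.

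\paragraph{The integers.}
Draw $m\log n$ fresh random sums. Let $F$ consist of the unit vectors and the seed parts of their comparisons, so $M=O(m\log^2n)$. Apply Lemma~\ref{lem:sample} to the linear matroid with weights $|\bar g\cdot z|$. All but an expected $O(1/\log n)$ fraction of the sums $q$ satisfy:
\begin{itemize}
\item[(B)] the seed part $\bar g$ of every comparison of $q$ is spanned by $\{f\in F:|f\cdot z|\le|\bar g\cdot z|\}$.
\end{itemize}
Compute $\tilde z$ by Lemma~\ref{lem:compress}, and set
\[ \tilde x_i:=n^2(g_{x_i}\cdot\tilde z+2Kni)+ni,\qquad \tilde y_j:=n^2(g_{y_j}\cdot\tilde z+2Kj)+j. \]

\paragraph{Correctness.}
Comparing $(i,j)$ with $(k,l)$ under these integers gives the difference
\begin{equation}\label{eq:diff}
n^2(g\cdot\tilde z+2K\iota)+\iota,\qquad\text{where }\iota:=n(i-k)+(j-l).
\end{equation}
As $0<|\iota|<n^2$, this is never zero.

Suppose that $q$ satisfies (A) and (B) and has only tame comparisons. Take one of them, with vector $g$ and margin $\rho$. In case (i), write $g=(g_a-g_c)+(g_b-g_d)$; an edge $e$ with $g_e\ne0$ lies on the tree path from $a$ to $c$ or from $b$ to $d$. In case (ii), use the four paths to $0$. Either way, (A) gives $|z_e|\le2\rho$ whenever $g_e\ne0$. These coefficients have total absolute value at most $8n$, so $|\bar g\cdot z|\le\rho+16n\rho\le K\rho$. Together with (B), this shows that $g$ is covered.

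If $\rho>0$, then $|g\cdot\tilde z|\ge K^8$, so \eqref{eq:diff} has the sign of $g\cdot z$. If $\rho=0$, then $|g\cdot\tilde z|\le K$, so \eqref{eq:diff} has the sign of $\iota$, which is our rule for ties. Thus $q$ is faithful.

\paragraph{Running time.}
Building $\mathcal B$ and sorting $W$ take $O(n^2+m^3\log n)$ time. Each value of $\wt$ is then one binary search, so $T$ takes $n\log^{O(1)}n$ time. The seed parts of all $g_u$ take $O(nm)$ time. Lemma~\ref{lem:compress} takes $O(m^3\log^2n+n^2)$ time. The numbers $g_u\cdot\tilde z$ are computed from the root down, with $O(1)$ additions of $O(n)$-word integers per edge. Since $m^3=O(n^2/\log^2n)$, the total is $O(n^2)$.
\end{proof}

\section{Searching among Long Integers}\label{sec:int}

In this section, we locate all sums of two lists of long integers among a given subset of the sums. We drop the tildes, and assume that the $n^2$ sums are distinct.

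For a sum $q$, let $r_k(q)$ be the distance from $q$ to the nearer of the one or two sums at rank distance $k$ from it. Set
\[ \ell:=\log^2n,\qquad a:=\log^{10}n,\qquad b:=\log^{14}n. \]
A distance between $r_a(q)$ and $r_b(q)$ separates $q$ from all but polylogarithmically many sums, without isolating it. The following lemma says that a suitable distance can usually be borrowed from another entry of a small random grid. Its proof considers sums of $\ell$ elements from each list, an idea inspired by the Kikuchi graphs in lower bounds for locally decodable codes \cite{AGKM23}.

\begin{lemma}\label{lem:scales}
Let $\delta$ be a function on the sums with $0\le\delta(q)\le r_a(q)$. Choose $i_1,\ldots,i_\ell,j_1,\ldots,j_\ell$ independently and uniformly, and put $q_{gh}:=x_{i_g}+y_{j_h}$. With probability $1-O(1/\log n)$, there is a position $(g,h)\ne(1,1)$ with
\[ \delta(q_{11})\le\delta(q_{gh})\le4r_b(q_{11}). \]
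\end{lemma}
\begin{proof}
Call a choice $\sigma$ of the $2\ell$ indices a \emph{state}, and let $S(\sigma):=\sum_gx_{i_g}+\sum_hy_{j_h}$. For $A\subseteq\R$, let $\mu(A)$ be the number of states $\sigma$ with $S(\sigma)\in A$. There are $n^{2\ell}$ states in all. In a state with $S=S(\sigma)$, a position holding the sum $q$ is \emph{flat} if
\begin{equation}\label{eq:flat}
\mu\big([S-2r_b(q),\,S+2r_b(q)]\big)<2\,\mu\big((S-r_a(q)/2,\,S+r_a(q)/2)\big).
\end{equation}
We refer to these as the large and the small interval. The small interval has mass at least $1$, since it contains $S$.

\paragraph{Few positions are flat.}
Fix all indices except $i_1$ and $j_1$. Then $S=\theta+q$ for a constant $\theta$, where $q=q_{11}$ ranges over all sums. We count the sums $q$ that make position $(1,1)$ flat and for which $r_b(q)$ is attained to the right of $q$; the other side is symmetric.

Take a window of at most $b$ consecutive sums. Let $q_1<\cdots<q_k$ be such sums in the window, with pairwise rank distance at least $a$. For $t<t'$, we have
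\[ \max\{r_a(q_t),r_a(q_{t'})\}\le q_{t'}-q_t\le r_b(q_t). \]
So the small intervals are pairwise disjoint, and that of $q_{t'}$ lies in the large interval of $q_t$. By \eqref{eq:flat}, each small interval has more mass than all later ones together. Hence $2^{k-1}\le n^{2\ell}$, and the window contains at most $a(2\ell\log n+1)$ of the sums being counted. It follows that $(1,1)$ is flat with probability $O(a\ell\log n/b)=O(1/\log n)$.

\paragraph{The other positions share few scales.}
Fix a state. For $1\le k\le2\ell\log n$, let $\pi_k$ be the least $\pi$ with $\mu([S-\pi,S+\pi])\ge2^k$. Suppose a position holding $q$ is not flat. Some power $2^k$ exceeds the mass of its small interval and is at most the mass of its large interval. Assign the position to this $k$; then
\[ r_a(q)/2\le\pi_k\le2r_b(q). \]
For each $k$, let the \emph{leader} be a position assigned to $k$ whose sum $q'$ maximizes $\delta$. Every other position assigned to $k$, holding a sum $q$, satisfies
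\[ \delta(q)\le\delta(q')\le r_a(q')\le2\pi_k\le4r_b(q). \]
Thus only flat positions and leaders can lack a partner as in the lemma. The probability of lacking a partner, and that of being flat, are the same at all $\ell^2$ positions. The former is therefore at most $O(1/\log n)+2\ell\log n/\ell^2=O(1/\log n)$.
\end{proof}

Next, we view the sums as strings. Let $D:=n^6$. By translating the lists, assume that all inputs are nonnegative and all sums are less than $D^{L-1}$, where $L=O(n)$ is a power of two. Add one uniformly random integer from $[0,D^{L-1})$ to every $x_i$. Each sum $q$ is now a string of $L$ digits in base $D$. Write $u_t:=D^{L-t}$, and let $q[t]:=\lfloor q/u_t\rfloor$ be its prefix of length $t$. Clearly, $q[t]=q'[t]$ implies $|q-q'|<u_t$. W.h.p., the following hold as well.
\begin{itemize}
\item[(P1)] \emph{If $0\le t<L$ and $|q-q'|\le u_{t+1}$, then $q[t]=q'[t]$.}
For a given pair, it suffices to consider the largest such $t$. The random shift separates the pair with probability at most $1/D$, and there are at most $n^4$ pairs.
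\item[(P2)] \emph{No sum has a zero digit after its first digit.}
Each of these $O(n^3)$ digits is uniform. Consequently, in adding $x_i$ and $y_j$, a carry leaves such a position exactly when the two digits there add up to at least $D$.
\item[(P3)] \emph{Distinct prefixes of the same length are distinct modulo $p$}, where $p$ is a random prime below $n^{10}$. This is Karp--Rabin fingerprinting \cite{KR87}: there are $O(n^5)$ differences, each with $O(n\log n)$ prime factors.
\end{itemize}
We tabulate all prefixes of all inputs modulo $p$ in $O(nL)$ time. By (P2), any digit of any sum, and the fingerprint of any prefix, then take $O(1)$ time.

Let $Q$ be a set of sums, which we call \emph{references}. A length $t$ is \emph{valid} for $q$ if some reference has the prefix $q[t]$. The references with a given prefix form a range in sorted order; we regard an empty range as sitting at the position where that prefix would be inserted. The next lemma is a variant of the prefix search of Belazzougui, Boldi, Pagh and Vigna \cite{BBPV10}.

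\begin{lemma}\label{lem:prefix}
We can sort and preprocess $Q$ in $O(|Q|\log^2n)$ expected time so that, given a sum $q$ and $0\le t<L$, we can decide in $O(\log\log n)$ time whether $t$ is valid for $q$. If it is, we also get the ranges of references with prefixes $q[t]$ and $q[t+1]$.
\end{lemma}
\begin{proof}
Binary search on fingerprints finds the longest common prefix of two sums in $O(\log n)$ time, so we can sort $Q$. Consider the dyadic intervals $\nu=[c,c')$ of $[0,L)$. For a prefix $w$ of length $c$, call $(\nu,w)$ \emph{active} if the references with prefix $w$ have at least two different prefixes of length $c'$.

We store $[0,L)$ with the empty prefix. For each active $(\nu,w)$ and each half $\nu'$ of $\nu$, we store $(\nu',w')$ for every prefix $w'$ of a reference that extends $w$ and whose length is the left endpoint of $\nu'$. With each pair, we keep its range of references. Every such $w'$ is a prefix of a reference whose longest common prefix with a neighbor in $Q$ has length in $\nu$. So there are $O(|Q|\log n)$ pairs, and we can generate them from neighboring references. Their ranges are found by binary search, and we put them in a hash table with $O(1)$ lookup time \cite{FKS84}.

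To answer a query, consider the chain of dyadic intervals from $[0,L)$ down to $[t,t+1)$. Pair each with the prefix of $q$ whose length is its left endpoint. If a pair is stored, then so is the previous one. Binary search finds the last stored pair $(\nu,w)$ in $O(\log\log n)$ time. Suppose $t$ is valid. Then either $\nu=[t,t+1)$, or $(\nu,w)$ is not active, since otherwise the next pair would be stored. In both cases, the range of $w$ is the range of $q[t]$. So we decide validity by comparing $q[t]$ with the prefix of one reference in that range.

To extend the prefix by one digit, we check whether the first and last references in the range have the same next digit. If so, one comparison of digits suffices. Otherwise, we are at a branching node of the trie of $Q$. These nodes have $O(|Q|)$ children in total. We keep the children of each in a predecessor structure, which has $O(\log\log n)$ query time on $O(\log n)$-bit keys \cite{Wil83}.
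\end{proof}

A set $Z$ of sums cuts the remaining sums into $|Z|+1$ consecutive, possibly empty, \emph{buckets}.

\begin{theorem}\label{thm:int}
Given two lists of $n$ integers of $O(n\log n)$ bits with distinct sums, and any set $Z$ of $O(n^2/s)$ sums, we can do the following in $O(n^2(\log\log n)^2)$ expected time. We sort $Z$, and find for each sum $q\notin Z$ a range of consecutive buckets. W.h.p., every range contains its sum. The expected number of ranges with more than $2b$ buckets is $O(n^2/\log n)$.
\end{theorem}
\begin{proof}
Let $Q$ consist of $Z$ and a fresh sample containing each sum with probability $1/s$. It suffices to find ranges of buckets of $Q$. W.h.p., $|Q|=O(n^2/s)$, and any $a$ consecutive sums include a reference. Let $\delta(q)$ be the distance from $q$ to the nearest reference other than $q$, so $\delta(q)\le r_a(q)$. Let $e(q)<L$ be the length of the longest prefix that $q$ shares with a reference other than $q$. By (P1),
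\begin{equation}\label{eq:e}
u_{e(q)+2}<\delta(q)<u_{e(q)}.
\end{equation}
With Lemma~\ref{lem:prefix} and binary search, we can compute any one value $e(q)$ in polylogarithmic time.

Choose random sequences $I$ and $J$ of $\ell-1$ indices each. A sum $q'$ \emph{suggests} the lengths in $\{0,e(q')-1,\ldots,e(q')+2\}\cap[0,L)$. We prepare the following sorted lists of lengths:
\begin{itemize}
\item for each $i$, those suggested by the sums $x_i+y_{j'}$ with $j'\in J$;
\item for each $j$, those suggested by the sums $x_{i'}+y_j$ with $i'\in I$;
\item one list of those suggested by the sums $x_{i'}+y_{j'}$ with $i'\in I$ and $j'\in J$.
\end{itemize}
For each $q=x_i+y_j$ outside $Q$, we binary search its three lists for the largest valid length $t$. We then take the range of references with prefix $q[t+1]$, and return the buckets between and adjacent to them.

\paragraph{Correctness.}
The valid lengths for $q$ are exactly $0,\ldots,e(q)$, so binary search applies, and the returned range contains $q$. By Lemma~\ref{lem:scales}, all but an expected $O(1/\log n)$ fraction of the sums $q$ have a sum $q'$, contributing to one of their lists, with $\delta(q)\le\delta(q')\le4r_b(q)$. Put $e:=e(q')$.

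By \eqref{eq:e}, we have $\delta(q)<u_e$, so $e(q)\ge e-1$ by (P1). If $e(q)\le e+2$, then $e(q)$ is suggested. In this case $t=e(q)$, no reference has the prefix $q[t+1]$, and we return a single bucket. Otherwise, $e+2$ is suggested and valid, so
\[ u_{t+1}\le u_{e+3}<\delta(q')/D\le r_b(q). \]
Then fewer than $2b$ sums have the prefix $q[t+1]$, and we return at most $2b$ buckets.

\paragraph{Running time.}
The fingerprints and Lemma~\ref{lem:prefix} take $O(n^2)$ time to set up, and the lists take $n\log^{O(1)}n$ time. Each list has $O(\ell^2)$ entries. So each sum makes $O(\log\log n)$ queries of $O(\log\log n)$ time each.
\end{proof}

\section{Sorting \texorpdfstring{$X+Y$}{X+Y}}\label{sec:main}

We can now assemble the algorithm.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:real}, and then apply Theorem~\ref{thm:int} to the resulting integers and the set $Z$. The set $Z$ defines \emph{real buckets} in the original order and \emph{integer buckets} in the new order. The real buckets are the external leaves of $\mathcal B$.

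All sums in an integer bucket compare alike with $Z$ under the integers. So if we search $\mathcal B$ using the integers, they all reach the same leaf. This defines a map $\varphi$ from integer buckets to real buckets, which we tabulate in $O(|Z|\log n)$ time using the integer ranks of $Z$. The map is monotone: where the searches for two integer buckets first diverge, the smaller one goes left. If $q$ is faithful, then $\varphi$ maps its integer bucket to its real bucket.

For each $q\notin Z$, we binary search the image under $\varphi$ of its range of integer buckets. Each step compares the real value of $q$ with the two ends of a real bucket. If no bucket containing $q$ is found, we search for $q$ in $\mathcal B$ directly. This takes $O(\log b)=O(\log\log n)$ time if $q$ is faithful and its range has at most $2b$ buckets. The other sums take $O(\log n)$ time each, and their expected number is $O(n^2/\log n)$.

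Finally, we mergesort each real bucket. The bucket of a given sum has expected size $O(s)$. By concavity of the logarithm, this step takes $O(n^2\log s)=O(n^2\log\log n)$ expected time.

The output is always correct, since every assignment to a bucket is checked with real comparisons. If the algorithm meets an inconsistency or exceeds $Cn^2\log n$ steps for a large constant $C$, we abort and mergesort all sums. Failures of the events that hold w.h.p.\ thus add only $O(n\log n)$ to the expected time. The total is $O(n^2(\log\log n)^2)$.
\end{proof}

\subsection{Discussion and Further Consequences}

Sorting pairwise sums is the only step that costs a logarithmic factor in the standard algorithms for the following problems.

\begin{corollary}
On a real RAM, the following problems have Las Vegas algorithms with $O(n^2(\log\log n)^2)$ expected time:
\begin{itemize}
\item Real 4SUM: given lists $A,B,C,E$ of $n$ reals, decide whether $0\in A+B+C+E$;
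\item sorting all pairwise $L_1$ or $L_\infty$ distances among $n$ points in $\R^d$, for constant $d$.
\end{itemize}
\end{corollary}
\begin{proof}
For 4SUM, sort $A+B$ and $C+E$, and scan them in opposite directions. For $L_\infty$, let $U$ be the list of all $dn$ coordinates, and sort $U+(-U)$. Each distance is the maximum of $2d$ entries whose ranks are now known, so counting sort finishes in $O(n^2)$ time. The $L_1$ metric embeds isometrically into $L_\infty$ in $2^d$ dimensions.
\end{proof}

In the same way, Real $k$-SUM takes $O(n^{k/2}(\log\log n)^2)$ expected time for every constant $k$ divisible by $4$.

Theorem~\ref{thm:main} does not reach the output size, and whether $O(n^2)$ time is possible remains open. One factor of $\log\log n$ comes from the search over suggested lengths, and the other from Lemma~\ref{lem:prefix}. Sorting the buckets of polylogarithmic size would also have to be made faster. It also remains open to derandomize the algorithm, and to avoid multiplying and dividing reals, which we need only in Lemma~\ref{lem:compress}.

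\begin{thebibliography}{AGKM23}
\small
\bibitem[AGKM23]{AGKM23} O.~Alrabiah, V.~Guruswami, P.~K. Kothari, and P.~Manohar. A near-cubic lower bound for 3-query locally decodable codes from semirandom CSP refutation. In \emph{STOC}, 2023.
\bibitem[AV26]{AV26} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.
\bibitem[BBPV10]{BBPV10} D.~Belazzougui, P.~Boldi, R.~Pagh, and S.~Vigna. Fast prefix search in little space, with applications. In \emph{ESA}, 2010.
\bibitem[Ben83]{Ben83} M.~Ben-Or. Lower bounds for algebraic computation trees. In \emph{STOC}, 1983.
\bibitem[Cha98]{Cha98} T.~M. Chan. Backwards analysis of the Karger--Klein--Tarjan algorithm for minimum spanning trees. \emph{Inf. Process. Lett.}, 67, 1998.
\bibitem[CVX23]{CVX23} T.~M. Chan, V.~Vassilevska Williams, and Y.~Xu. Fredman's trick meets dominance product: Fine-grained complexity of unweighted APSP, 3SUM counting, and more. In \emph{STOC}, 2023.
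\bibitem[CX24]{CX24} T.~M. Chan and Y.~Xu. Simpler reductions from Exact Triangle. In \emph{SOSA}, 2024.
\bibitem[DMO]{TOPP} E.~D. Demaine, J.~S.~B. Mitchell, and J.~O'Rourke, editors. The Open Problems Project, Problem 41: Sorting $X+Y$ (pairwise sums).
\bibitem[FKS84]{FKS84} M.~L. Fredman, J.~Koml\'os, and E.~Szemer\'edi. Storing a sparse table with $O(1)$ worst case access time. \emph{J. ACM}, 31, 1984.
\bibitem[FPS26a]{FPS26a} N.~Fischer, A.~Polak, and J.~Schmidt. 3SUM is really hard: A real-to-integer reduction. arXiv:2610.10153, 2026.
\bibitem[FPS26b]{FPS26b} N.~Fischer, A.~Polak, and J.~Schmidt. Real-to-integer reduction for all-pairs shortest paths. arXiv:2611.04847, 2026.
\bibitem[Fre76a]{Fre76a} M.~L. Fredman. How good is the information theory bound in sorting? \emph{Theor. Comput. Sci.}, 1, 1976.
\bibitem[Fre76b]{Fre76b} M.~L. Fredman. New bounds on the complexity of the shortest path problem. \emph{SIAM J. Comput.}, 5, 1976.
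\bibitem[FT87]{FT87} A.~Frank and \'E.~Tardos. An application of simultaneous Diophantine approximation in combinatorial optimization. \emph{Combinatorica}, 7, 1987.
\bibitem[Han20]{Han20} Y.~Han. Sorting real numbers in $O(n\sqrt{\log n})$ time and linear space. \emph{Algorithmica}, 82, 2020.
\bibitem[HPSS75]{HPSS75} L.~H. Harper, T.~H. Payne, J.~E. Savage, and E.~Straus. Sorting $X+Y$. \emph{Commun. ACM}, 18, 1975.
\bibitem[HT02]{HT02} Y.~Han and M.~Thorup. Integer sorting in $O(n\sqrt{\log\log n})$ expected time and linear space. In \emph{FOCS}, 2002.
\bibitem[KKT95]{KKT95} D.~R. Karger, P.~N. Klein, and R.~E. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. \emph{J. ACM}, 42, 1995.
\bibitem[KLM19]{KLM19} D.~M. Kane, S.~Lovett, and S.~Moran. Near-optimal linear decision trees for $k$-SUM and related problems. \emph{J. ACM}, 66, 2019.
\bibitem[KR87]{KR87} R.~M. Karp and M.~O. Rabin. Efficient randomized pattern-matching algorithms. \emph{IBM J. Res. Dev.}, 31, 1987.
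\bibitem[Lam92]{Lam92} J.-L. Lambert. Sorting the sums $(x_i+y_j)$ in $O(n^2)$ comparisons. \emph{Theor. Comput. Sci.}, 103, 1992.
\bibitem[SS95]{SS95} W.~Steiger and I.~Streinu. A pseudo-algorithmic separation of lines from pseudo-lines. \emph{Inf. Process. Lett.}, 53, 1995.
\bibitem[Wil83]{Wil83} D.~E. Willard. Log-logarithmic worst-case range queries are possible in space $\Theta(N)$. \emph{Inf. Process. Lett.}, 17, 1983.
\end{thebibliography}

\end{document}
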